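\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bv}{\mathbf v}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cG}{\mathcal G}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gap}{\operatorname{gap}}

\title{Tilted Solid-On-Solid is rough at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $(2+1)$D Solid-On-Solid (SOS) model is expected to be rough at all temperatures as soon as its slope is nonzero. Laslier and Lubetzky proved a Gaussian free field limit when both coordinates of the slope are positive and the temperature is low enough, first with an auxiliary potential and then without it.

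We prove that the variance of SOS height differences diverges for every nonzero slope and every temperature. For slopes along an axis or a diagonal we show, again at every temperature, that the variance averaged over distances up to $n$ is at least $c(\log n)^{1/3}$. Along a free boundary we obtain the bound $c\log n$, with $c$ independent of the temperature. Both rates extend to general convex interactions at non-integer slopes, where only qualitative roughness was known at all temperatures. We do not obtain a scaling limit. The proofs rest on a planar duality for a pair of SOS surfaces and on two opposing estimates for vortex correlations.
\end{abstract}

\maketitle

\section{Introduction}

A height function model on $\Z^2$ is given by an even, convex and unbounded function $V\colon\Z\to[0,\infty)$. It assigns to $h\colon\Z^2\to\Z$, viewed modulo an additive constant, the formal weight
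\[
\exp\Big[-\sum_e V(\nabla h(e))\Big]\,.
\]
The SOS model at inverse-temperature $\beta$ has $V(k)=\beta|k|$, and the $|\nabla\phi|^p$ models have $V(k)=\beta|k|^p$ with $p\geq1$. To impose a slope $\theta\in\mathbb R^2$, one works on the $N\times N$ torus with $h(x+Ne_i)=h(x)+\lfloor\theta_iN\rfloor$. As $N\to\infty$ these measures converge to Sheffield's gradient Gibbs measure $\mu_\theta$ (see Section~\ref{sec:limits}). Our subject is the growth of
\[
D(x):=\Var\big(h(x)-h(0)\big)\,.
\]

At $\theta=0$ the SOS model has a roughening transition. The variance is logarithmic at small $\beta$ \cite{FS81} and bounded at large $\beta$ \cite{BW82}, and a single threshold $\beta_{\mathrm R}$ separates the two behaviors \cite{Lam22}. For $\theta\neq0$ the rigid phase is expected to disappear. Three kinds of results support this.

At low temperature, Laslier and Lubetzky \cite{LL24} proved convergence to the Gaussian free field (GFF), and $D(x)\sim c\log|x|$, for SOS with an added pinning potential. Their sequel \cite{LL26} proves the GFF limit without the potential, and also for 3D Ising interfaces. Both papers perturb around lozenge tilings, and require $\theta_1,\theta_2>0$ and $\beta\geq\beta_0(\theta)$. Slopes $(\theta_1,0)$, whose study goes back to \cite{BGV01}, are posed as an open problem in \cite[\S1.3]{LL24}.

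At high temperature, Lammers and Ott \cite{LO24} proved roughness at every slope, and Ott and Schweiger \cite{OS25} proved a logarithmic lower bound.

At arbitrary temperature, Sheffield \cite{She05} proved that $\mu_\theta$ is rough for every $V$ and every $\theta\notin\Z^2$. (This is often quoted for irrational slopes, but in the plane it covers all non-integer ones.) His argument gives no rate.

Thus it was not known, for instance, whether SOS is rough at slope $(1,0)$ and low temperature, or at slope $(1,1)$ and intermediate temperature. To our knowledge, no rate of divergence was known for tilted SOS outside the two perturbative regimes.

\subsection{Main results}
The first result has no potential, no condition on $\beta$, and no condition on the slope other than being nonzero.

\begin{maintheorem}\label{thm:rough}
For the SOS model with any $\beta>0$ and any $\theta\neq0$, under $\mu_\theta$ one has $D(x)\to\infty$ as $|x|\to\infty$.
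\end{maintheorem}

The new cases are the integer slopes. Together with \cite{Lam22}, this completes the classification: SOS is rigid exactly when $\theta=0$ and $\beta>\beta_{\mathrm R}$. The theorem is specific to SOS. For $p=2$, subtracting a plane turns an integer slope into slope $0$, which is rigid at large $\beta$.

We turn to rates. Throughout, $\bv$ is either $e_1$ or $e_1+e_2$, and
\[
\bar D(n):=\frac1n\sum_{t=1}^nD(t\bv)\,,\qquad
\rho(a):=\begin{cases}a&\text{for the SOS model,}\\ \dist(a,\Z)&\text{for any other $V$,}\end{cases}\qquad(a>0)\,.
\]

\begin{maintheorem}\label{thm:bulk}
Let $\theta$ be a positive multiple of $\bv$ with $\rho(\theta\cdot\bv)>0$. There is $c=c(V,\theta)>0$ such that, under $\mu_\theta$,
\[
\bar D(n)\geq c(\log n)^{1/3}\qquad\text{for all large $n$}\,.
\]
In particular, this holds for SOS at every $\beta>0$ and every slope $(a,0)$ or $(a,a)$ with $a>0$.
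\end{maintheorem}

The last result concerns cylinders. Given integers $N\geq8$, $m,L\geq1$ and $L'\geq0$, the \emph{cylinder} has vertex set $\{x\in\Z^2:-L'\leq\det(\bv,x)\leq L\}$ modulo $N\bv$. The heights satisfy $h(x+N\bv)=h(x)+m$ and are free on the two extreme lines. To tilt the surface across the cylinder as well, we allow an extra weight $e^{u\Sigma}$. Here $\Sigma$ is the sum of $h$ over a period of the top line minus the same sum over the bottom line, and $u$ is any real number for which the weights are summable. We call $\Z\bv$ \emph{the row}. It is a free boundary when $L'=0$. The cylinder is \emph{symmetric} if $L'=L$ and $u=0$.

\begin{maintheorem}\label{thm:free}
There is an absolute constant $c>0$ such that, for every $V$ and every cylinder with $L'=0$,
\[
\bar D(n)\geq c\,\rho(m/N)^2\log n\qquad\text{for all }8\leq n\leq N\,.
\]
\end{maintheorem}

\begin{remark}
These theorems go beyond \cite{LL24,LL26} in the range of temperatures, slopes and interactions, but their conclusions are weaker than a GFF limit and they do not contain those results. We reach the conjectured order $\log n$ only as a lower bound along a free boundary. In the bulk our rate falls short of it, and needs a slope with a mirror symmetry.
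\end{remark}

\subsection{Proof ideas}
We compare two independent surfaces $h,g$ by Sheffield's cluster swapping \cite{She05}. The set where they differ splits into random clusters, and exchanging $h$ and $g$ on a cluster preserves the law. If the surfaces hardly fluctuate and $g$ is above $h$ on average, then this offset must be carried by a large cluster. Sheffield uses translations to produce an offset strictly between two integers, and hence two large disjoint clusters. (A related use of translations appears in \cite{AGL01}.) At an integer slope there is no such offset.

\subsubsection{Duality}
Two SOS surfaces can be exchanged at no cost wherever their vertical walls touch. As a result, the clusters of $(h,g)$ are disjoint from the shifted clusters of $(g-1,h(\cdot+\bv))$. The two offsets add up to $1+\theta\cdot\bv$, so both can be positive even at an integer slope. Sheffield's non-coexistence theorem then gives Theorem~\ref{thm:rough}.

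\subsubsection{Scales}
We split the variance along the row into dyadic scales. If a range of scales carries little variance, then the two disjoint clusters both meet prescribed intervals of the row. On a free boundary this contradicts planarity. So every scale contributes, which is Theorem~\ref{thm:free}.

\subsubsection{Vortices}
In the bulk the two clusters can interlace, but then the boundary of one of them crosses the row many times. By an exploration argument, this makes the correlation $G$ of a vortex pair large. Such links between level lines and dual correlations were found for particular models at zero slope in \cite{AHPS21,EL23}. In the other direction, an uncertainty inequality in the style of Pitaevskii and Stringari \cite{PS91} shows that $G$ is small when the heights fluctuate little. It needs a four-point bound, which we derive from the theory of Lorentzian polynomials \cite{BH20}, used much as in \cite{BLP23}. Comparing the two estimates gives Theorem~\ref{thm:bulk}.

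\subsection{Open problems and future directions}
The exponent $1/3$ should be $1$. The loss occurs in Proposition~\ref{prop:upper}, which bounds the vortex correlation at one scale by its sum over all smaller scales. It would also be desirable to dispense with the mirror symmetry. A logarithmic upper bound, and the scaling limit, remain open for slopes $(\theta_1,0)$ at low temperature.

\section{Setup and cluster swapping}\label{sec:setup}

\subsection{Marks, clusters and flips}\label{sec:marks}
We recall the construction of \cite[Ch.~8]{She05} in a convenient form. Let $h,g$ be independent samples on a torus or a cylinder, and put $\xi=g-h$ and $s=g+h$. Given $\nabla s$, the weight of an edge $e$ is $W_e(\nabla\xi(e))$, where
\[
W_e(d)=\exp\Big[-V\Big(\frac{\nabla s(e)+d}2\Big)-V\Big(\frac{\nabla s(e)-d}2\Big)\Big]\,,\qquad d\equiv\nabla s(e)\pmod2\,.
\]
The field $u$ contributes a function of $\nabla s$ only. The function $W_e$ is even, tends to $0$, and is nonincreasing in $|d|$ by convexity. We give each edge a \emph{mark} $k_e\geq0$ with $k_e\equiv\nabla s(e)\pmod 2$, and replace its weight by
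\begin{equation}\label{eq:weight}
\big(W_e(k_e)-W_e(k_e+2)\big)\,\mathbf 1\{|\nabla\xi(e)|\leq k_e\}\,.
\end{equation}
This leaves the law of $(h,g)$ unchanged. Given $(h,g)$ the marks are independent, and
\begin{equation}\label{eq:marks}
\P(k_e\geq k\mid h,g)=W_e(k)/W_e(\nabla\xi(e))
\end{equation}
for $k\geq|\nabla\xi(e)|$ of the right parity. We call $\xi$ \emph{admissible} if $|\nabla\xi|\leq k$ and $\nabla\xi\equiv k\pmod 2$ on every edge. Given $\nabla s$ and $k$, all admissible $\xi$ have the same weight.

Under $\P$, the function $\xi$ is defined only up to a constant. Let $\fm$ be the infinite measure that gives each choice of this constant the weight assigned by $\P$. A \emph{normalization} is a rule that selects one constant, and it restricts $\fm$ to a copy of $\P$.

An edge $e=pq$ is \emph{open} if $|\xi(p)|+|\xi(q)|>k_e$, and \emph{closed} otherwise. The endpoints of an open edge have the same nonzero sign. A \emph{cluster} is a component of the open edges on $\{\xi\neq0\}$, and it is positive or negative according to this sign. To \emph{flip} a cluster is to replace $\xi$ by $-\xi$ on it, that is, to exchange $h$ and $g$ there. Flips preserve admissibility and the set of clusters. Hence they preserve $\fm$.

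\begin{lemma}\label{lem:basic}
\textup{(a)} The law of $h(y)-h(x)$ is log-concave.

\textup{(b)} $\Var(h(x)-h(y))\leq\Var(h(x)-h(z))+\Var(h(y)-h(z))$ for all $x,y,z$.
\end{lemma}
\begin{proof}
(a) Normalize $\xi(x)=-1$. If the differences of $h$ and $g$ between $x$ and $y$ are $t-1$ and $t+1$, then $\xi(y)=1$, so the cluster of $y$ misses $x$. Flipping it makes both differences equal to $t$, and this map is injective.

(b) Normalize $\xi(z)=0$. Given $(\nabla s,k,|\xi|)$ the signs of the clusters are independent and uniform, so $\E[\xi(x)\xi(y)]\geq0$. This expectation is twice the covariance of $h(x)-h(z)$ and $h(y)-h(z)$.
\end{proof}

We use two standard facts about log-concave laws on $\Z$. A bound on the first absolute moment gives uniform exponential tails, and weak convergence implies convergence of moments.

\subsection{The infinite-volume measure}\label{sec:limits}

\begin{theorem}[{\cite[Ch.~6, 8, 9]{She05}}]\label{thm:sheffield}
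For every $\theta\in\mathbb R^2$ there is a unique ergodic gradient Gibbs measure $\mu_\theta$ with finite specific free energy and $\E[h(x)-h(0)]=\theta\cdot x$. It is extremal among gradient Gibbs measures.
\end{theorem}

\begin{lemma}\label{lem:limits}
The tori of slope $\theta$ converge locally to $\mu_\theta$. If $\theta$ is a positive multiple of $\bv$, then so do the symmetric cylinders with $m=\lfloor N\theta\cdot\bv\rfloor$, as $L\to\infty$ and then $N\to\infty$. In both cases $D(x)$ converges. Moreover, for $L\geq L_0(N)$ and every edge $e$ within distance $2$ of the row, $\P(|\nabla h(e)|>t)\leq Ce^{-t/C}$ with $C=C(V,\theta)$.
\end{lemma}
\begin{proof}
Let $H=\sum_eV(\nabla h(e))$, and let $|\Lambda|$ be the number of sites. A rounded plane shows that $\sum_he^{-H}\geq e^{-C|\Lambda|}$. Summing freely along a spanning tree shows that $\sum_he^{-H/2}\leq e^{C|\Lambda|}$. By Jensen's inequality, $\E H\leq2\log\E e^{H/2}\leq C|\Lambda|$.

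On a cylinder, the transfer kernel between the increments on successive lines is strictly positive and summable, hence compact on $\ell^2$. By the Perron--Frobenius theorem, the law far from both ends converges as $L\to\infty$ to a law invariant under all translations. For this law, and for the torus, we therefore have $\E V(\nabla h(e))\leq C$ on every edge. Lemma~\ref{lem:basic}(a) gives the tail bound, and Lemma~\ref{lem:basic}(b) then gives $D(x)\leq C|x|$.

So subsequential limits exist as $N\to\infty$. They are translation-invariant gradient Gibbs measures with finite energy per site. Their mean slope is $\theta$, where for cylinders we use the mirror symmetry. Since $D(x)\leq C|x|$, the ergodic theorem shows that almost every ergodic component has slope $\theta$. Such a component equals $\mu_\theta$ by Theorem~\ref{thm:sheffield}. The variances converge by log-concavity.
\end{proof}

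\subsection{Splitting the variance into scales}
On a cylinder, identify the row with $\Z_N$ and write $h(t)$ for $h(t\bv)$. The increments along the row are stationary, and their sum over a period is constant. Hence there are numbers $S(\kappa)\geq0$, indexed by the nonzero $\kappa\in\frac{2\pi}N\Z\cap(-\pi,\pi]$, such that
\[
\Var\Big(\sum_tf(t)h(t)\Big)=\sum_\kappa\Big|\sum_tf(t)e^{i\kappa t}\Big|^2S(\kappa)\qquad\text{whenever }\sum_tf(t)=0\,.
\]
The variance carried by the scale $2^j$, $j\geq0$, is measured by
\[
b_j:=\sum_\kappa\min\big(4^j\kappa^2,\,4^{-j}\kappa^{-2}\big)S(\kappa)\,.
\]
We write $h_B$ and $\xi_B$ for the averages of $h$ and $\xi$ over a set $B$.

\begin{lemma}\label{lem:fourier}
The following hold with an absolute constant $C$.

\textup{(a)} $\sum_{j:\,2^j\leq n}b_j\leq C\bar D(n)$.

\textup{(b)} If $i\leq j$ and $B,B'$ are intervals of $2^i$ sites inside an interval of $8\cdot2^j$ sites, then $\Var(h_B-h_{B'})\leq C\sum_{l=i}^jb_l$.

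\textup{(c)} $4^{-i}D(2^i\bv)\leq Cb_i$.
\end{lemma}
\begin{proof}
Compare the coefficients of $S(\kappa)$. In (a), the coefficient on the left is at most $C\min(1,n^2\kappa^2)$, while $\frac1n\sum_{t\leq n}|1-e^{i\kappa t}|^2\geq c\min(1,n^2\kappa^2)$. In (b), the coefficient on the left is at most $C\min(1,4^j\kappa^2)\min(1,4^{-i}\kappa^{-2})$. This is bounded by a constant times the coefficient in $b_l$, for the $l\in[i,j]$ that makes $2^l|\kappa|$ closest to $1$. In (c), the coefficient on the left is at most $\min(\kappa^2,4^{1-i})$, and $|\kappa|\leq\pi$.
\end{proof}

\section{A planar duality for SOS: proof of Theorem~\ref{thm:rough}}\label{sec:duality}

For an edge $e$, put $\gap_e=\min_eg-\max_eh$, the extrema being over its two endpoints. Let $\cG(h,g)$ be the graph with vertices $\{h<g\}$ and edges $\{e:\gap_e>0\}$. We view it as a subset of the plane, or of the cylinder, with straight edges.

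\begin{lemma}\label{lem:gap}
In the SOS model, given $(h,g)$, an edge $e$ is an open edge of a positive cluster with probability $1-e^{-2\beta\max(\gap_e,0)}$. In particular, every positive cluster is contained in $\cG(h,g)$.
\end{lemma}
\begin{proof}
Let $e=pq$. We may assume $\xi(p),\xi(q)>0$, since otherwise $\gap_e\leq0$ and the claim is trivial. Here $W_e(d)=\exp[-\beta\max(|d|,|\nabla s(e)|)]$, and
\[
\xi(p)+\xi(q)-\max\big(|\nabla\xi(e)|,|\nabla s(e)|\big)=2\min\big(\xi(p),\,\xi(q),\,g(p)-h(q),\,g(q)-h(p)\big)=2\gap_e\,.
\]
Now apply \eqref{eq:marks} with $k=\xi(p)+\xi(q)$.
\end{proof}

\begin{lemma}[Duality]\label{lem:duality}
Let $Th=h(\cdot+\bv)$. For any integer-valued $h,g$, the sets $\cG(h,g)$ and $\cG(g-1,Th)+\bv/2$ are disjoint.
\end{lemma}
\begin{proof}
A vertex $p$ of the second graph satisfies $g(p)\leq h(p+\bv)$. An edge $pq$ of it satisfies $g(q)\leq h(p+\bv)$, and likewise with $p,q$ exchanged.

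Let $\bv=e_1+e_2$. The shifted graph lies in the dual lattice, and the shift of the edge $\{p,p+e_i\}$ crosses only the edge $\{p+e_i,p+\bv\}$. The inequality $g(p+e_i)\leq h(p+\bv)$ excludes that edge from $\cG(h,g)$.

Let $\bv=e_1$. The shift of a vertex $p$ is the midpoint of $\{p,p+e_1\}$, and $g(p)\leq h(p+e_1)$ excludes that edge from $\cG(h,g)$. A shifted vertical edge meets the square grid only at its endpoints. The shift of $\{p-e_1,p\}$ covers the vertex $p$ and halves of the two excluded edges next to it. In this case $g(p)\leq h(p)$, so $p\notin\cG(h,g)$.
\end{proof}

We also need the following result. For the form stated here, see \cite[Thm.~1.5]{DRT19}.

\begin{theorem}[{\cite[Ch.~9]{She05}}]\label{thm:noncoex}
There is no translation-invariant, positively associated bond percolation on $\Z^2$ that almost surely has exactly one infinite cluster and exactly one infinite dual cluster.
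\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
By symmetry we may assume $\theta_1,\theta_2\geq0$. Take $\bv=e_1+e_2$, so that $\theta\cdot\bv>0$. Suppose that $D(x_n)$ is bounded along a sequence with $|x_n|\to\infty$. We use standard facts on Gibbs measures from \cite{Geo11}.

\smallskip\noindent\emph{Step 1: a stationary Gibbs measure.}
The field $h-h(x_n)+\lfloor\theta\cdot x_n\rfloor$ is bounded in $L^2$ at the origin, and satisfies the DLR equations away from $x_n$. A subsequential limit is a Gibbs measure on heights, with integrable heights and with gradient law $\mu_\theta$. Since $\mu_\theta$ is extremal, almost every extremal component also has these two properties. Fix one and call it $\nu$.

Let $\nu'$ be the law of $h(\cdot+e_i)$ under $\nu$. It is extremal and has the same gradient law as $\nu$, so it is absolutely continuous with respect to $\sum_{\ell\in\Z}(\nu+\ell)$. Distinct extremal measures are mutually singular. Hence $\nu'=\nu+\ell$ for some $\ell\in\Z$, and comparing means gives $\ell=\theta_i$. Thus $h(x)-\theta\cdot x$ is stationary under $\nu$. It has trivial tail, so it is mixing. Also $\nu$ is positively associated, being a limit of finite-volume measures that satisfy the FKG lattice condition.

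\smallskip\noindent\emph{Step 2: a percolation.}
Let $h\sim\nu$ and $g\sim\nu+1$ be independent, and let $\tau_e$ be i.i.d.\ exponential variables of rate $2\beta$. Put $\omega=\{e:\gap_e>\tau_e\}$. By Lemma~\ref{lem:gap}, $\omega$ has the law of the set of open edges of positive clusters. It is translation-invariant and ergodic. It is increasing in $(g,-h,-\tau)$, hence positively associated.

It also has finite energy. Indeed, raising $g$ on a finite set of vertices can make any given finite set of gaps positive, and decreases no gap. Changing finitely many $\tau_e$ then sets those edges as desired and keeps the state of all others. Both operations take events of positive probability to events of positive probability. By \cite{BK89}, each of $\omega$ and its dual has at most one infinite cluster.

\smallskip\noindent\emph{Step 3: both percolate.}
By the DLR equations, flipping a finite cluster preserves the joint law. So $\xi(0)$ has zero mean on the event that the cluster of $0$ is finite. As $\E\xi(0)=1$, there is an infinite positive cluster with positive probability.

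The pair $(g-1,Th)$ also consists of independent Gibbs samples, and their mean difference is $\theta\cdot\bv>0$. By the same argument and Lemma~\ref{lem:gap}, the graph $\cG(g-1,Th)$ has an infinite component with positive probability. By Lemma~\ref{lem:duality}, its shift lies in the dual of $\omega$. By ergodicity, both $\omega$ and its dual percolate almost surely. This contradicts Theorem~\ref{thm:noncoex}.
\end{proof}

\section{Rigid scales and disjoint clusters: proof of Theorem~\ref{thm:free}}\label{sec:scales}

This section gives a finite-scale version of Step~3 on an arbitrary cylinder.

\begin{lemma}\label{lem:flip}
Let $A,B$ be sets of vertices and $\delta>0$, and suppose that $\P(|\xi_A-\xi_B|\geq\delta)\leq\epsilon$. With probability at least $1-2\epsilon$, for every choice of the constant with $\xi_B>\delta$, some positive cluster meets both $A$ and $B$. The same holds for $\xi_B<-\delta$ and negative clusters.
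\end{lemma}
\begin{proof}
Adding a positive constant to $\xi$ only enlarges the positive clusters. So it suffices to treat the normalization $\xi_B\in(\delta,\delta+1]$, in which $\P(\xi_A<0)\leq\epsilon$.

Flip all clusters that meet $A$ but not $B$. This is a measure-preserving involution, and it does not change $\xi_B$. It replaces $\xi_A$ by $2\sigma-\xi_A$, where $\sigma$ is the contribution to $\xi_A$ of the clusters that meet both sets. If none of these is positive and $\xi_A\geq0$, then $2\sigma-\xi_A\leq0$, so the image satisfies $\xi_B-\xi_A>\delta$. Hence that event has probability at most $\epsilon$. The last claim follows by symmetry.
\end{proof}

For an interval $B$ of the row, let $[B]$ be the segment of the row from $\min B$ to $\max B+1$. Write $a=m/N$ and $\rho=\rho(a)$.

\begin{proposition}\label{prop:two}
There is an absolute constant $c_0>0$ with the following property. Let $i\leq j$, and let $B_1,\dots,B_4$ be intervals of $2^i$ sites, not necessarily distinct, inside an interval of $8\cdot2^j\leq N$ sites. Suppose that $\rho>0$ and
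\[
\sum_{l=i}^jb_l\leq c_0\rho^2\,.
\]
Then with probability at least $1/4$ the constant in $\xi$ can be chosen so that a positive cluster $\mathcal C$ meets $B_1$ and $B_3$, while some curve in the cylinder joins $[B_2]$ to $[B_4]$ and is disjoint from $\mathcal C$.
\end{proposition}
\begin{proof}
Put $\delta=\rho/6$ and $\Delta_p=(Th)_{B_p}-h_{B_p}$. This is an increment of $h$ over $2^i$ steps divided by $2^i$, so it has mean $a$. By Lemma~\ref{lem:fourier} and Chebyshev's inequality, if $c_0$ is small then each of the events
\[
|\xi_{B_p}-\xi_{B_q}|\geq\delta\,,\qquad|\Delta_p-a|\geq\delta
\]
has probability at most $\frac1{100}$. Note that $(g,Th)$ is again a pair of independent samples.

\smallskip\noindent\emph{The SOS model.}
Normalize $\xi_{B_1}\in(\delta,\delta+1]$. The difference for the pair $(g-1,Th)$ is $\xi'=1-\xi+Th-h$. Outside an event of probability $\frac2{100}$,
\[
\xi'_{B_2}=1-\xi_{B_2}+\Delta_2>a-3\delta>\delta\,.
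\]
Give the second pair its own marks, and apply Lemma~\ref{lem:flip} to both pairs. Outside a further event of probability $\frac4{100}$, a positive cluster $\mathcal C$ of $\xi$ meets $B_1$ and $B_3$, and a positive cluster of $\xi'$ meets $B_2$ and $B_4$. By Lemmas~\ref{lem:gap} and~\ref{lem:duality}, the latter cluster shifted by $\bv/2$ contains the required curve.

\smallskip\noindent\emph{General $V$.}
The averages of $g-h$ and of $g-Th$ over $B_1$ differ by $\Delta_1$. If $|\Delta_1-a|<\delta$ then $\dist(\Delta_1,\Z)>5\delta$, so one of the two averages is at distance more than $2\delta$ from $\Z$. Modulo $1$ they have the same law. Hence with probability at least $\frac{99}{200}$ we can normalize so that $\xi_{B_1}\in(2\delta,1-2\delta)$.

Discarding probability $\frac1{100}$, we also have $\xi_{B_2}-1<-\delta$. Discarding a further $\frac4{100}$, Lemma~\ref{lem:flip} gives a positive cluster $\mathcal C$ of $\xi$ that meets $B_1$ and $B_3$, and a negative cluster of $\xi-1$ that meets $B_2$ and $B_4$. These lie in $\{\xi\geq1\}$ and $\{\xi\leq0\}$, so they are disjoint.
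\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
We may assume $\rho>0$. Let $w=2^j\leq n/8$ and $B_p=[2(p-1)w,(2p-1)w)$ for $p=1,\dots,4$. The segments $[B_p]$ are disjoint and lie in this cyclic order on one boundary circle of the cylinder. By the Jordan curve theorem, a curve from $B_1$ to $B_3$ meets every curve from $[B_2]$ to $[B_4]$. So the conclusion of Proposition~\ref{prop:two} with $i=j$ is impossible, and $b_j>c_0\rho^2$. Sum over $j$ and apply Lemma~\ref{lem:fourier}(a).
\end{proof}

\section{Vortex correlations}\label{sec:vortex}

From now on the cylinder is symmetric, with $m=\lfloor N\theta\cdot\bv\rfloor$ for $\theta$ as in Theorem~\ref{thm:bulk}, with $N$ large, and with $L\geq L_0(N)$. Constants may depend on $V$ and $\theta$.

\subsection{Definitions}
We want a face of the graph between any two consecutive sites $x,x+1$ of the row. If $\bv=e_1+e_2$, this is the unit square bisected by the row. If $\bv=e_1$, we replace each edge of the row by two parallel edges, one slightly above it and one slightly below, each with potential $V/2$. This does not change the law of $h$. The construction of Section~\ref{sec:marks} applies edge by edge. For SOS, an open parallel edge of a positive cluster still has positive gap. So Proposition~\ref{prop:two} holds for this graph too. In both cases we call the face between $x$ and $x+1$ the \emph{row face} $x$.

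Close the two ends of the cylinder by faces, so that the graph lies on a sphere. Gradients of height functions are the integer $1$-forms with circulation $\pm m$ around the two end faces and $0$ around the others. For an integer function $q$ on row faces with total zero, let $Z(q)$ be the total weight of the forms whose circulation around each row face $x$ is $q(x)$ instead of $0$.

For $\eta\in\Z^{\Z_N}$ with $\sum\eta=m$, let $\psi(\eta)$ be the partition function of the upper half of the cylinder with increments $\eta$ along the row. Set $\psi=0$ for all other $\eta$, and normalize so that $\|\psi\|_2=1$. The lower half is the mirror image of the upper half. Therefore $\psi^2$ is the law of the increments along the row, and
\begin{equation}\label{eq:mirror}
\frac{Z(q)}{Z(0)}=\sum_\eta\psi(\eta)\psi(\eta+q)\,.
\end{equation}
The correlation of a vortex pair is
\[
G(y-x):=\frac{Z(\delta_x-\delta_y)}{Z(0)}=\big\langle\psi(\cdot+\delta_x),\psi(\cdot+\delta_y)\big\rangle\,.
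\]
It is even, positive definite, and takes values in $(0,1]$. For $r=2^j$ with $16r\leq N$, put
\[
M_j:=\Big(r\sum_{4r\leq d<8r}G(d)^2\Big)^{1/2}\,,\qquad\chi_j:=\sum_{|d|<4r}G(d)\,.
\]

\subsection{A four-point inequality}

\begin{lemma}\label{lem:gauss}
For all row faces $x,y,x',y'$,
\[
\frac{Z(\delta_x-\delta_y-\delta_{x'}+\delta_{y'})}{Z(0)}\leq2\,G(x-x')G(y-y')+2\,G(x-y)G(x'-y')\,.
\]
\end{lemma}
\begin{proof}
For a homogeneous polynomial $P=\sum c_\alpha z^\alpha$, let $\mathcal N(P)=\sum c_\alpha z^\alpha/\alpha!$. We use three facts from \cite{BH20}.
\begin{itemize}
\item If $P$ is bivariate and its coefficients form a positive log-concave sequence, then $\mathcal N(P)$ is Lorentzian (Example~2.26 there).
\item If $\mathcal N(P_1)$ and $\mathcal N(P_2)$ are Lorentzian, then so is $\mathcal N(P_1P_2)$ (Corollary~3.8 there).
\item If $\mathcal N(P)$ is Lorentzian and $|\alpha|=\deg P-2$, then the matrix $(c_{\alpha+\delta_f+\delta_{f'}})_{f,f'}$ has at most one positive eigenvalue (by the definition).
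\end{itemize}
Take one variable for each face. Orient each edge $e$, and let $e^+,e^-$ be the faces on its left and right and $V_e$ its potential. Consider
\[
P=\prod_e\ \sum_{|t|\leq R}e^{-V_e(t)}z_{e^+}^{R+t}z_{e^-}^{R-t}\,.
\]
Its coefficients are the total weights of the forms bounded by $R$ with prescribed circulations. Let $R\to\infty$. We find that the positive matrix
\[
Q_{ff'}=Z(\delta_f+\delta_{f'}-\delta_y-\delta_{x'})\,,
\]
indexed by row faces, has at most one positive eigenvalue.

Consequently, for a nonzero $w\geq0$, the form $\tilde Q(\alpha,\gamma)=Q(\alpha,w)Q(\gamma,w)-Q(\alpha,\gamma)Q(w,w)$ is positive semidefinite. For $\alpha,\gamma\geq0$, Cauchy--Schwarz gives $|\tilde Q(\alpha,\gamma)|\leq Q(\alpha,w)Q(\gamma,w)$. Hence
\[
Q(\alpha,\gamma)Q(w,w)\leq2Q(\alpha,w)Q(\gamma,w)\,.
\]
Take $\alpha=\delta_x$, $\gamma=\delta_{y'}$ and $w=\delta_y+t\delta_{x'}$ with $t=Q_{y'y}/Q_{y'x'}$, and use $Q(w,w)\geq2tQ_{yx'}$. This yields
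\[
Q_{xy'}Q_{yx'}\leq2\,(Q_{xy}Q_{y'x'}+Q_{xx'}Q_{y'y})\,,
\]
which is the claim.
\end{proof}

\subsection{Small fluctuations make vortex correlations small}

\begin{proposition}\label{prop:upper}
There are absolute constants $c_1,C>0$ such that, whenever $16\cdot2^j\leq N$,
\[
\chi_{j+1}\leq(1+C\sqrt{b_j})\,\chi_j\,,\qquad\text{and}\qquad M_j\leq\chi_j\quad\text{if }b_j\leq c_1\,.
\]
\end{proposition}
\begin{proof}
Let $r=2^j$. We start with two simple bounds. By Cauchy--Schwarz, $\chi_{j+1}\leq\chi_j+4M_j$. Next, if $I,I'$ are intervals of $4r$ sites, then positive definiteness gives $\sum_{x\in I,y\in I'}G(y-x)\leq4r\chi_j$. Summing over $I'=I,\,I+4r,\,I+8r$ gives $\sum_{0\leq d<8r}G(d)\leq3\chi_j$, and so $\chi_{j+1}\leq6\chi_j$.

Let $A(x,y)=G(y-x)$ when $0\leq x<r$ and $4r\leq y-x<8r$, and let $A(x,y)=0$ otherwise. Define an operator $O$ on $\ell^2$ by
\[
(Of)(\eta)=\sum_{x,y}A(x,y)f(\eta+\delta_x-\delta_y)\,.
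\]
Then $\langle\psi,O\psi\rangle=\sum A^2=M_j^2$. By \eqref{eq:mirror} and Lemma~\ref{lem:gauss},
\[
\|O\psi\|^2\leq2\sum_{x,y,x',y'}A(x,y)A(x',y')G(x-x')G(y-y')+2M_j^4\leq2M_j^2\big(\chi_{j+1}^2+M_j^2\big)\,.
\]
The last step is Schur's test, as $|x-x'|,|y-y'|<8r$ in the sum. The same bound holds for $\|O^*\psi\|^2$.

Let $\Phi(\eta)$ be $h_{[r,2r)}-h_{[-r,0)}$ minus its mean. Adding $\delta_x-\delta_y$ to $\eta$ raises $h$ by one on $(x,y]$. When $A(x,y)\neq0$, this increases $\Phi$ by exactly one. Hence $O\Phi-\Phi O=O$. Since $\|\Phi\psi\|^2\leq Cb_j$ by Lemma~\ref{lem:fourier}(b),
\[
M_j^2=\langle O^*\psi,\Phi\psi\rangle-\langle\Phi\psi,O\psi\rangle\leq C\sqrt{b_j}\,M_j\,(\chi_j+M_j)\,.
\]
If $b_j\leq c_1$ with $c_1$ small, this gives $M_j\leq2C\sqrt{b_j}\,\chi_j\leq\chi_j$, and both claims follow. If $b_j>c_1$, the first claim follows from $\chi_{j+1}\leq6\chi_j$.
\end{proof}

\subsection{Cluster boundaries make vortex correlations large}

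\begin{lemma}\label{lem:explore}
Let $x\neq y$ be row faces, let $o$ be a vertex of $x$, and let $t\geq1$. Let $\mathcal E$ be the event that $\xi(o)=t$, that the cluster $\mathcal C$ of $o$ contains a vertex of $y$, and that $x,y$ lie in the same component of the complement of $\mathcal C$ in the sphere. Then $\fm(\mathcal E)\leq G(y-x)^2$.
\end{lemma}
\begin{proof}
Fix $\nabla s$ and $k$. We will map the admissible $\xi$ in $\mathcal E$ injectively to forms $d$ with $|d|\leq k$, with $d\equiv k\pmod2$, and with circulation $2(\delta_x-\delta_y)$. This suffices. Indeed, the forms $\frac12(\nabla s\pm d)$ have vortices $\pm(\delta_x-\delta_y)$, and by \eqref{eq:weight} the map preserves weights. The total weight of all such marked pairs of forms, divided by $Z(0)^2$, is $G(y-x)^2$.

\smallskip\noindent\emph{The walk.}
A \emph{corner} is a sector between two consecutive edges at a vertex. Start from the corner of $x$ at $o$. From a corner at a vertex $p$, examine the edge $pq$ that bounds it counterclockwise. If this edge is closed, cross it to the next corner at $p$. If it is open, slide along it to the corner at $q$ in the same face. This traces the boundary of a component of the complement of $\mathcal C$. So on $\mathcal E$ the walk reaches a corner of $y$ before repeating itself, and we stop it the first time it does so.

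A closed edge is crossed at most once at each endpoint, and two such crossings have opposite directions. Let $\Gamma$ be the set of edges crossed exactly once. Write each $e\in\Gamma$ as $p_eq_e$, where $p_e\in\mathcal C$ is the endpoint at which it was crossed. Let $\gamma$ be the form equal to $1$ on $p_e\to q_e$ for $e\in\Gamma$, and to $0$ on all other edges. The faces visited form a dual walk from $x$ to $y$, so $\gamma$ has circulation $\delta_y-\delta_x$.

\smallskip\noindent\emph{The map.}
Form an auxiliary graph as follows. Delete each $e\in\Gamma$, and attach to $q_e$ a new vertex $z_e$ by an edge with mark $k_e-\xi(p_e)$. Put $\xi(z_e)=0$. Since $e$ is closed, $\xi$ is admissible on the auxiliary graph. On that graph, flip the clusters of the function $\xi-1$ that contain some $z_e$, and call the result $\xi'-1$.

Then $\xi'$ is admissible on the auxiliary graph, and $\xi'(z_e)=2$. The flipped clusters lie in $\{\xi\leq0\}$, so $\xi'=\xi$ on $\mathcal C$. In particular,
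\begin{equation}\label{eq:closed}
\xi(p_e)+|\xi'(q_e)-2|\leq k_e\qquad\text{for }e\in\Gamma\,.
\end{equation}
On the original graph, define $d=\nabla\xi'-2\gamma$. It has the required parity and circulation. It satisfies $|d|\leq k$ off $\Gamma$ by admissibility, and on $\Gamma$ by \eqref{eq:closed}.

\smallskip\noindent\emph{Injectivity.}
Given $d$, rerun the walk while carrying a value $\ell$, initially $t$. At the vertex $p$, declare $pq$ closed if $\ell+|\ell+d(p\to q)|\leq k_{pq}$. When sliding along an edge $pq$, add $d(p\to q)$ to $\ell$.

By induction this reproduces the original walk, with $\ell=\xi(p)$ throughout. Indeed, an examined edge outside $\Gamma$ has both endpoints in $\mathcal C$, so $d=\nabla\xi$ on it. An edge of $\Gamma$ is examined only from $p_e$, and is declared closed by \eqref{eq:closed}. So $d$ determines $\Gamma$, $\gamma$ and the auxiliary graph. It then determines $\xi'$, because $\xi'(o)=t$. Flipping the same clusters again recovers $\xi$.
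\end{proof}

\begin{proposition}\label{prop:lower}
Let $i\leq j$ and $16\cdot2^j\leq n\leq N$. If $\sum_{l=i}^jb_l\leq c_0\rho^2$, then
\[
M_j\geq\frac{c\,2^{j-i}}{\sqrt{\log n}}\,.
\]
\end{proposition}
\begin{proof}
We first bound the marks near the row. Extend $V$ by linear interpolation, so that $W_e(k)\leq e^{-2V_e(k/2)}$ by convexity. If $|\nabla h(e)|,|\nabla g(e)|\leq t/4$, then \eqref{eq:marks} bounds the conditional probability that $k_e>t$ by $e^{-2V_e(t/2)+2V_e(t/4)}\leq Ce^{-t/C}$. With Lemma~\ref{lem:limits}, this shows that the marks on the edges of row faces have uniform exponential tails.

Let $w=2^i$, $r=2^j$ and $B=[0,w)$. For $K=C\log n$ with $C$ large, with probability at least $7/8$ we have
\begin{equation}\label{eq:K}
\sum_{e\in\partial x}k_e\leq K\qquad\text{for all }x\in B\,.
\end{equation}
Let $B'=B+d$, where $d\in[5r,7r]$ is a multiple of $w$. Apply Proposition~\ref{prop:two} with $B_1=B_2=B$ and $B_3=B_4=B'$. With probability at least $1/8$, both its conclusion and \eqref{eq:K} hold.

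On this event, let $U$ be the component of the complement of $\mathcal C$ that contains the curve. Move along $[B]$ from the endpoint of the curve towards a vertex of $\mathcal C$, and stop at the first vertex $o$ of $\mathcal C$ that is met. The row passes only through vertices and row faces. So the last face traversed is a row face $x\in B$ that lies in $U$, and $o\in\{x,x+1\}$. In the same way, some row face $y\in B'$ lies in $U$ and has a vertex in $\mathcal C$.

Some edge $e$ of $x$ is closed, since otherwise $x$ would be all of $U$. At the endpoints of that edge, $|\xi|\leq k_e$. Hence $1\leq\xi(o)\leq K$ by admissibility and \eqref{eq:K}. Summing Lemma~\ref{lem:explore} over $x,y,o$ and $t$, we obtain
\[
\frac18\leq2K\sum_{x\in B}\sum_{y\in B'}G(y-x)^2\,.
\]
There are at least $2r/w$ choices of $d$. They give disjoint intervals $B'$, and always $4r\leq y-x<8r$. Summing over them gives $r/(4w)\leq2K(w/r)M_j^2$, as claimed.
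\end{proof}

\section{Concluding Theorem~\ref{thm:bulk}}

Fix a large $n$, and take a symmetric cylinder as in Section~\ref{sec:vortex} with $N\geq n$. For large $N$, the quantity $\rho=\rho(m/N)$ is at least $\frac12\rho(\theta\cdot\bv)>0$. Put $J=\lfloor\log_2n\rfloor-5$ and
\[
\Xi:=1+\sum_{j=0}^Jb_j\leq1+C\bar D(n)\,,
\]
where the inequality is Lemma~\ref{lem:fourier}(a). Since $\chi_0\leq7$, Proposition~\ref{prop:upper} and Cauchy--Schwarz give
\begin{equation}\label{eq:chi}
\chi_j\leq7\exp\Big(C\sum_{l<J}\sqrt{b_l}\Big)\leq7e^{C\sqrt{\Xi J}}\qquad\text{for all }j\leq J\,.
\end{equation}

Let $\epsilon=\min(c_0\rho^2,c_1)$. The set $\{0,\dots,J\}$ contains $\lceil\Xi/\epsilon\rceil$ disjoint intervals of length $\ell=\lfloor(J+1)/\lceil\Xi/\epsilon\rceil\rfloor$. If $\ell=0$, then $\Xi\geq cJ$. Otherwise $\ell\geq cJ/\Xi$, and one of these intervals, say $[i,j]$, has $\sum_{l=i}^jb_l\leq\epsilon$. Propositions~\ref{prop:lower} and~\ref{prop:upper}, together with \eqref{eq:chi}, give
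\[
\frac{c\,2^{\ell}}{\sqrt{\log n}}\leq M_j\leq\chi_j\leq7e^{C\sqrt{\Xi J}}\,.
\]
Taking logarithms, $J/\Xi\leq C\sqrt{\Xi J}$. In either case $\Xi\geq cJ^{1/3}$. Therefore
\[
1+C\bar D(n)\geq c(\log n)^{1/3}\,,
\]
with constants that depend only on $V$ and $\theta$. Let $L\to\infty$ and then $N\to\infty$. By Lemma~\ref{lem:limits}, the same inequality holds under $\mu_\theta$, which proves the theorem.\qed

\begin{thebibliography}{99}

\bibitem{AGL01} M.~Aizenman, S.~Goldstein and J.~L. Lebowitz. Bounded fluctuations and translation symmetry breaking in one-dimensional particle systems. \emph{J. Stat. Phys.} 103 (2001).

\bibitem{AHPS21} M.~Aizenman, M.~Harel, R.~Peled and J.~Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498.

\bibitem{BGV01} T.~Bodineau, G.~Giacomin and Y.~Velenik. On entropic reduction of fluctuations. \emph{J. Stat. Phys.} 102 (2001).

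\bibitem{BH20} P.~Br\"and\'en and J.~Huh. Lorentzian polynomials. \emph{Ann. of Math.} 192 (2020).

\bibitem{BLP23} P.~Br\"and\'en, J.~Leake and I.~Pak. Lower bounds for contingency tables via Lorentzian polynomials. \emph{Israel J. Math.} 253 (2023).

\bibitem{BW82} R.~Brandenberger and C.~E. Wayne. Decay of correlations in surface models. \emph{J. Stat. Phys.} 27 (1982).

\bibitem{BK89} R.~M. Burton and M.~Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.} 121 (1989).

\bibitem{DRT19} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189 (2019).

\bibitem{EL23} D.~van Engelenburg and M.~Lis. An elementary proof of phase transition in the planar XY model. \emph{Comm. Math. Phys.} 399 (2023).

\bibitem{FS81} J.~Fr\"ohlich and T.~Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81 (1981).

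\bibitem{Geo11} H.-O. Georgii. \emph{Gibbs Measures and Phase Transitions}, 2nd ed. De Gruyter, 2011.

\bibitem{Lam22} P.~Lammers. A dichotomy theory for height functions. arXiv:2211.14365.

\bibitem{LO24} P.~Lammers and S.~Ott. Delocalisation and absolute-value-FKG in the solid-on-solid model. \emph{Probab. Theory Related Fields} 188 (2024).

\bibitem{LL24} B.~Laslier and E.~Lubetzky. Tilted Solid-On-Solid is liquid: scaling limit of SOS with a potential on a slope. arXiv:2409.08745.

\bibitem{LL26} B.~Laslier and E.~Lubetzky. GFF for 3D Ising interfaces in three moves of Tetris. arXiv:2611.16943.

\bibitem{OS25} S.~Ott and F.~Schweiger. Quantitative delocalization for solid-on-solid models at high temperature and arbitrary tilt. arXiv:2505.16804.

\bibitem{PS91} L.~Pitaevskii and S.~Stringari. Uncertainty principle, quantum fluctuations, and broken symmetries. \emph{J. Low Temp. Phys.} 85 (1991).

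\bibitem{She05} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304 (2005).

\end{thebibliography}

\end{document}
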